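\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{para}[thm]{\bf}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\sX}{\mathcal X}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\hc}{\widehat c}
\newcommand{\hch}{\widehat{\rm ch}}
\newcommand{\hdeg}{\widehat{\deg}\,}
\DeclareMathOperator{\rk}{rk}
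\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}

\title{A height gap for vector bundles and finite monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Bogomolov conjecture for moduli spaces of vector bundles on a curve over $\Qb$. The height of a semistable bundle is defined by the arithmetic second Chern character. We show that it is bounded below by a positive constant, depending only on the curve and the rank, unless the unitary monodromy is virtually abelian. This determines the subvarieties of the moduli space in which small points are dense. It also shows that a connection whose reductions underlie $\mathcal D$-modules is isotrivial as soon as its underlying bundle has small height.
\end{abstract}
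\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, connected curve over $\Qb\subset\C$, and $E$ a semistable vector bundle of degree $0$ on $X$. One calls $E$ \emph{Nori finite} if it is trivialized by a finite \'etale cover. The problem of recognizing this property arithmetically arises in the study of Grothendieck's $p$-curvature conjecture. For a connection $M=(E,\nabla)$, Esnault and Kisin \cite{EK18} strengthen the vanishing of the $p$-curvatures to the condition
\begin{quote}
$\fD:$ the reduction of $M$ at almost every prime underlies a module over the full ring of differential operators.
\end{quote}
They prove that such an $M$ is isotrivial if $E$ is Nori finite. Their main input is a finiteness theorem over finite fields, obtained by iterating Frobenius on the moduli space of bundles and applying \cite{LS77}.

Over a number field there is no Frobenius. In rank $1$ the tool that replaces it is the N\'eron--Tate height. It vanishes exactly on torsion points, and the Bogomolov conjecture, proved by Ullmo \cite{Ull98} and Zhang \cite{Zha98}, describes the subvarieties on which it takes arbitrarily small values on dense sets. In this paper we establish the corresponding theory in every rank.

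A \emph{model} of $X$ is a regular, projective, flat scheme $\sX$ over the integers $\sO_K$ of a number field $K\subset \Qb$, with $\sX\otimes\Qb=X$. A model of $E$ is a hermitian vector bundle $\sE$, on some model of $X$, which extends $E$. We put
$$ h(\sE)=\frac{\hdeg\big(2\hc_2(\sE)-\hc_1(\sE)^2\big)}{[K:\Q]},\qquad h(E)=\inf_{\sE} h(\sE). $$
The arithmetic Bogomolov--Gieseker inequality (\cite{Mor94}, see also \cite{Sou94}) and the Hodge index theorem give $h(E)\ge 0$. On line bundles, $h$ is a N\'eron--Tate height (\cite{Fal84}, \cite{Hri85}).

We say that $E$ is \emph{virtually abelian} if its pullback to some finite \'etale cover is a successive extension of line bundles of degree $0$. For polystable $E$, this means that the unitary monodromy group attached to $E$ by Narasimhan and Seshadri \cite{NS65} has an abelian subgroup of finite index. Our main result is the following.

\begin{thm}\label{thm:gap}
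There is an $\epsilon(X,r)>0$ such that every semistable bundle $E$ of rank $r$ and degree $0$ on $X$ with $h(E)<\epsilon(X,r)$ is virtually abelian.
\end{thm}

No bound is imposed on the field of definition of $E$, and sums of torsion line bundles show that the exception is needed. The constant has the form $\epsilon_r/c(X)$, where $\epsilon_r$ depends only on $r$. Applied to $\End(E)$, the theorem sharpens the Bogomolov--Gieseker inequality in any degree: if $E$ is semistable of rank $r$ and $\End(E)$ is not virtually abelian, then every model satisfies
$$ \hdeg\big(2r\,\hc_2(\sE)-(r-1)\,\hc_1(\sE)^2\big)\ \ge\ \tfrac12\,\epsilon(X,r^2)\,[K:\Q]. $$

Let $\sM_X$ be the moduli space of semistable bundles of rank $r$ and degree $0$. We identify its points with polystable bundles. By Jordan's theorem there is a finite \'etale cover $q:X'\to X$ on which all virtually abelian points of $\sM_X$ split into line bundles (Lemma~\ref{lem:jordan}). We fix one, and set
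$$\hat h(E)=h(q^*E)/\deg q\ \le\ h(E).$$
Let $A$ be the Jacobian of $X'$, and $\Sigma:A^r\to\sM_{X'}$ the direct sum map. The Bogomolov conjecture for $\sM_X$ then takes the following form.

\begin{thm}\label{thm:bog}
\begin{itemize}
\item[(1)] A point $E\in\sM_X(\Qb)$ has $\hat h(E)=0$ if and only if it is Nori finite.
\item[(2)] For an irreducible closed subvariety $Y\subset\sM_X$, the following are equivalent.
\begin{itemize}
\item[(a)] For all $\eta>0$, the points with $\hat h<\eta$ are Zariski dense in $Y$.
\item[(b)] The Nori finite points are Zariski dense in $Y$.
\item[(c)] The image $q^*Y\subset\sM_{X'}$ equals $\Sigma(t+A_0)$, for an abelian subvariety $A_0\subset A^r$ and a torsion point $t$.
\end{itemize}
\end{itemize}
\end{thm}

For connections we obtain an extension of the criterion of Esnault and Kisin from Nori finite bundles to bundles of small height.

\begin{thm}\label{thm:D}
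Let $M=(E,\nabla)$ be a connection of rank $r$ on $X$ which satisfies $\fD$. Then $M$ is isotrivial if and only if $\hat h(E)<\epsilon(X',r)/\deg q$.
\end{thm}

We do not prove that $\fD$ alone implies isotriviality. Theorem~\ref{thm:D} reduces that question, for curves over $\Qb$, to an upper bound for a height, and we do not know how to obtain this bound from $\fD$.

The search for a canonical height on $\sM_X$ was proposed by Moriwaki \cite[Introduction]{Mor94}, who also asked whether $h(\sE)=0$ forces $E$ to be torsion (\emph{loc.~cit.}, Question F). He treated line bundles and varieties with abelian fundamental group \cite[Prop.~3.2]{Mor96}. A bundle with $h(\sE)=0$ is polystable \cite{Mor95}, so Theorem~\ref{thm:bog} includes that case. The point of Theorem~\ref{thm:gap} is the uniformity, which is not a formal consequence of a description of the zeros of the height. Gasbarri \cite{Gas03} constructed an intrinsic height on $\sM_X$, and bounded it from above on bundles coming from the fundamental group scheme. Heights attached to more general metrics on $\mathbb P(E)$ are studied in \cite{Zha26}.

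Theorem~\ref{thm:gap} is a counterpart of Breuillard's height gap for finite sets of matrices \cite{Bre11}. From the proof of that theorem by Chen, Hurtado and Lee \cite{CHL21} we borrow the idea of using an almost law of the unitary group \cite{Tho13}. They apply the product formula to the trace of such a word. In our situation the monodromy is in general transcendental, it is defined separately at each archimedean place, and it has no meaning at the finite ones. The main task is to find a substitute for the product formula.

The paper is arranged as follows. In \S\ref{sec:heights} we collect the facts on heights that we need. In \S\ref{sec:fibres} we show that if a bundle has small height, then the subspaces of largest arithmetic degree in a suitable fibre are parallel. The method is that of Bogomolov's restriction theorem (compare \cite[Lem.~3.2]{Mor95}), with the elementary transformation replaced by one of small parabolic weight, realized on a ramified cover as in \cite{Bis97}. In \S\ref{sec:gap} we use an almost law to produce a subspace of large degree which can be parallel only if the monodromy satisfies a law. This proves Theorem~\ref{thm:gap}. The other two theorems are deduced in \S\ref{sec:small}.

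\section{Heights of hermitian vector bundles}\label{sec:heights}

\begin{para}\label{para:conv}
We take number fields to be totally imaginary. Archimedean data are chosen at one embedding from each conjugate pair, and transported to the other. We use the arithmetic characteristic classes of \cite{GS90}. From now on all arithmetic degrees over $\sO_K$ are divided by $[K:\Q]$, and a class of codimension $2$ on a model is identified with its degree. For a hermitian bundle $\sV$ of any degree we put $h(\sV)=-2\,\hch_2(\sV)$, which agrees with the definition above. We write $V$ for the corresponding bundle on $X$.

These numbers do not change when we enlarge $K$ or pull back to a dominating model, and we do both freely. In particular, a filtration of $V$ by subbundles may be assumed to extend to a filtration of $\sV$ by subbundles: one resolves the closure of the corresponding section of the flag bundle. Subbundles and quotients carry the induced metrics.
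\end{para}

\begin{para}\label{para:facts}
We use four known facts.
\begin{itemize}
\item[(H1)] A hermitian $\Q$-line bundle $\xi$ of degree $0$ on $X$ has $\xi^2\le0$ (\cite{Fal84}, \cite{Hri85}).
\item[(H2)] If $V$ is semistable, then $h(\sV)\ge-\hc_1(\sV)^2/\rk V$ (\cite[Main Thm.]{Mor94}).
\item[(H3)] If $\sS\subset\sV$ is a subbundle, then $h(\sV)\ge h(\sS)+h(\sV/\sS)$. The difference is a positive multiple of the squared $L^2$-norm of the second fundamental form (\cite[\S 7]{Mor94}).
\item[(H4)] If $V$ is polystable of degree $0$, it has flat metrics at all archimedean places \cite{NS65}, and every such choice minimizes $h(\sV)$ among all metrics on $\sV$.
\end{itemize}
For (H4), write $\rk V\cdot h(\sV)$ as the sum of $2\rk V\cdot\hc_2-(\rk V-1)\hc_1^2$ and $-\hc_1^2$. A flat metric minimizes the first term by \cite[Thm.~6.3]{Mor94}. It minimizes the second because a change of metric adds a Dirichlet integral.

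We call $\sV$ \emph{flat} if all its metrics are flat. A subbundle of degree $0$ of a flat bundle has vanishing second fundamental form. It is therefore parallel at every archimedean place, and its induced metric is flat.

By (H3), a semistable bundle $E$ of degree $0$ with Jordan--H\"older factors $E_i$ satisfies $h(E)\ge\sum h(E_i)$. Equality holds if $E$ is polystable, as one sees by taking orthogonal sums of models.
\end{para}

\begin{lemma}\label{lem:tensor}
For $V$ semistable of degree $0$, put $\eta(\sV)=\sqrt{h(\sV)/\rk V}$. Then $\eta(\sV^\vee)=\eta(\sV)$, and
$$\eta(\sV\oplus\sW)\le\max\big(\eta(\sV),\eta(\sW)\big),\qquad \eta(\sV\otimes\sW)\le\eta(\sV)+\eta(\sW).$$
A bundle pulled back from $\Spec\sO_K$ has $\eta=0$.
\end{lemma}
\begin{proof}
Only the tensor product needs comment. Multiplicativity of $\hch$ gives
$$\eta(\sV\otimes\sW)^2=\eta(\sV)^2+\eta(\sW)^2-2\,\frac{\hc_1(\sV)}{\rk V}\cdot\frac{\hc_1(\sW)}{\rk W}.$$
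By (H1), the Cauchy--Schwarz inequality and (H2), the last product has absolute value at most $\eta(\sV)\eta(\sW)$.
\end{proof}

\begin{para}
A \emph{hermitian lattice} is a hermitian vector bundle $H$ on $\Spec\sO_K$. For a subspace $U\subset H\otimes\Qb$, we write $\hdeg U$ for the degree of the saturated sublattice that $U$ defines over a finite extension of $K$. One has
$$\hdeg U+\hdeg U'\le\hdeg(U\cap U')+\hdeg(U+U').$$
There is a Harder--Narasimhan filtration of $H$, compatible with extension of $K$ (\cite{Gra84}, \cite[App.~A]{Bos96}).
\end{para}

\begin{lemma}\label{lem:lattice}
Let $H$ be a hermitian lattice of rank $N$. Let $0\ne v\in H$ and $f\in H^\vee$ satisfy $\|v\|_\sigma\|f\|_\sigma\le e^{-1}$ for all $\sigma:K\to\C$. Then, after all the metrics have been multiplied by a suitable constant, there is a subspace $F$ with $v\in F\subset\ker f$ such that
$$\hdeg U\le\hdeg F-\frac1{4N}\qquad\text{for every subspace }U\ne F.$$
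\end{lemma}
\begin{proof}
Let $\lambda$ be the average of $-\log\|v\|_\sigma$. The line spanned by $v$ has degree at least $\lambda$, and the average of $\log\|f\|_\sigma$ is at most $\lambda-1$. As $H$ has at most $N$ slopes, some $\tau\in(\lambda-1,\lambda)$ is at distance at least $1/(2N+2)\ge1/4N$ from all of them. Let $F$ be the step of the Harder--Narasimhan filtration formed by the slopes greater than $\tau$.

Every line in $H/F$ has degree less than $\tau$, so $v\in F$. Every rank $1$ quotient of $F$ has degree greater than $\tau$, so $f$ vanishes on $F$. Now rescale so that $\tau=0$. Then non-zero quotients of $F$ have degree at least $1/4N$, and non-zero subspaces of $H/F$ have degree at most $-1/4N$. The assertion follows from
$$\hdeg U\le\hdeg F-\hdeg\big(F/(U\cap F)\big)+\hdeg\big((U+F)/F\big).\qedhere$$
\end{proof}

\section{Fibres of flat bundles}\label{sec:fibres}

\begin{para}\label{para:xhat}
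Let $\sX$ be a model and $x\in X(K)$, with closure $\bar x\subset\sX$. Since $\sX$ is regular, it is smooth over $\sO_K$ along $\bar x$. When we enlarge $K$, we make no modification of the model near $\bar x$. For each $\sigma:K\to\C$ choose a coordinate disc $B_\sigma=\{|z|<1\}\subset X_\sigma(\C)$ centred at $x$.

Fix a smooth convex function $\chi$ on $\mathbb R$ with $\chi(t)=0$ for $t\le1/2$ and $\chi(t)=t-1$ for $t\ge3/2$. Put $g=\chi(-\log|z|)$ on $B_\sigma$, and $g=0$ elsewhere. We denote by $\hat x$ the line bundle $\sO(\bar x)$ with the metric $\|1\|=e^{-g}$. Its curvature form $\omega$ is a probability measure on each $X_\sigma(\C)$, and $0\le g\le1/2$ on the support of $\omega$.
\end{para}

The next lemma is the only source of the dependence on $X$ in Theorem~\ref{thm:gap}.

\begin{lemma}\label{lem:point}
There is a constant $c=c(X)\ge1$ such that every model of $X$ is dominated by a model on which $x$ and the $B_\sigma$ can be chosen with $|\hat x^2|\le c$.
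\end{lemma}
\begin{proof}
Fix a projective model $\sX_0\subset\mathbb P^s$ over some $\sO_{K_0}$ with semistable fibres, and fix smooth metrics on its tangent bundle at the archimedean places. We may assume that the given model $\sX$ dominates the normal scheme $\sX_0\otimes\sO_K$. Choose a non-empty finite set $T$ of closed points of $\sX_0\otimes\sO_K$, outside which this scheme is smooth over $\sO_K$ and isomorphic to $\sX$.

Let $\zeta$ be a root of unity of large prime order. For a point $(t_0:\dots:t_s)$ of $T$, the polynomial $\sum t_iu^i$ has finitely many roots, and no reduction of $\zeta$ is one of them. So the hyperplane $\sum\zeta^iT_i=0$ misses all points above $T$. Let $x$ be a point where it meets $X$, and enlarge $K$ so that $x$ is rational. By the arithmetic B\'ezout theorem \cite{BGS94}, the Weil height of $x$ is bounded independently of $\zeta$.

Since $\bar x$ avoids $T$, the restriction of $\sO(\bar x)$ to $\bar x$ is dual to that of the relative dualizing sheaf of $\sX_0$. Its degree for the fixed metrics is therefore bounded in absolute value. By compactness we can choose the discs so that $|\log\|\partial/\partial z\||$ at $x$ is bounded in terms of the fixed metrics alone. Then the degree of $\hat x|_{\bar x}$ is also bounded. Finally $\hat x^2$ is the sum of this degree and the average of the numbers $\int g\,\omega\in[0,1/2]$.
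\end{proof}

\begin{para}\label{para:modif}
Fix $x$ and $c\ge1$ with $|\hat x^2|\le c$. Let $\sW$ be a flat bundle of rank $N$ on $\sX$, and $\sW_x$ the hermitian lattice obtained by restricting it to $\bar x$. Let $F\subset W_x$ be a subspace, which we may assume defined over $K$, and $\sF\subset\sW_x$ its saturated lattice. We construct a modification of $\sW$ which allows poles of order $1/n$ along $F$.

Cover $\sX$ by finitely many open sets on which $\bar x$ has an equation, and adjoin $n$-th roots of these equations to $\Qb(X)$. This gives a Galois cover $\pi:Z\to X$. After enlarging $K$, it extends to a morphism of models $\pi:\sZ\to\sX$ with $\pi^*\bar x=nD$, for an effective Cartier divisor $D$. We give $\sO(D)$ the metric $\|1\|=e^{-g/n}$, so that its class is $\hat x/n$. In this section all degrees on $Z$ and $\sZ$, geometric or arithmetic, are divided by $\deg\pi$. We omit $\pi^*$ from the notation, and we view $\sF$ as a bundle on $\sZ$ pulled back from $\Spec\sO_K$.

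As $D$ is a subscheme of $\pi^{-1}(\bar x)$, the bundle $\sF|_D$ is a subbundle of $\sW|_D$. Let $\sW'\subset\sW(D)$ be the inverse image of $\sF(D)|_D$. It is a vector bundle, and there is an exact sequence
$$0\to\sW\to\sW'\to\sF(D)|_D\to0.$$
Over $\pi^{-1}(B_\sigma)$, parallel transport from $x$ gives a holomorphic orthogonal decomposition $W=F\oplus F^\perp$. There we have $W'=F(D)\oplus F^\perp$, and we give $W'$ the orthogonal sum metric. Elsewhere $W'=W$, and we keep the given metric. The two prescriptions agree near the boundary of $\pi^{-1}(B_\sigma)$, where $g=0$.
\end{para}

\begin{lemma}\label{lem:modif}
One has
$$h(\sW')=h(\sW)-\frac2n\,\hdeg F-\frac{\dim F}{n^2}\,\hat x^2.$$
\end{lemma}
\begin{proof}
Let $\sN$ be the fibre product of $\sW'$ and $\sF(D)$ over $\sF(D)|_D$. The projections give two exact sequences of vector bundles
$$0\to\sW\to\sN\to\sF(D)\to0,\qquad 0\to\sF\to\sN\to\sW'\to0.$$
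We choose metrics on $\sN$ for which their Bott--Chern classes are equal.

Over $\pi^{-1}(B_\sigma)$ we have $\sN=F^\perp\oplus(F\otimes P)$, where $P$ is the bundle of pairs of sections of $\sO(D)$ which agree on $D$. Each sequence is the direct sum of the identity of $F^\perp$ and of the tensor product of $F$ with
$$0\to\sO\to P\to\sO(D)\to0,$$
for one of the two projections. The involution of $P$ exchanges the projections. Choose a metric on $P$ which is invariant under the involution, and which near the boundary is the standard metric of $P=\sO^2$. The resulting metric on $\sN$ extends, outside $\pi^{-1}(B_\sigma)$, by the orthogonal sum metric of $W\oplus F$.

The Bott--Chern class for ${\rm ch}_2$ of a metrized exact sequence is represented by a form given by a local formula. Namely, one moves the metrics on the two ends linearly to the induced ones, and adds the term given by the second fundamental form. This form is additive for orthogonal sums, and vanishes where the sequence splits holomorphically and isometrically. So the forms of our two sequences vanish outside $\pi^{-1}(B_\sigma)$, and they agree inside by symmetry. Hence
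$$\hch_2(\sW')-\hch_2(\sW)=\hch_2(\sF(D))-\hch_2(\sF)=\frac1n\,\hdeg F+\frac{\dim F}{2n^2}\,\hat x^2.\qedhere$$
\end{proof}

The following inequality is our substitute for the product formula.

\begin{prop}\label{prop:key}
Let $m$ be the supremum of $\hdeg U_x$ over all subbundles $U\subset W$ of degree $0$, including $U=0$. For every subspace $F\subset W_x$ and every integer $n>N$,
$$\hdeg F\le m+\frac n2\,h(\sW)+\frac{3Nc}n.$$
\end{prop}
\begin{proof}
We first describe the Harder--Narasimhan filtration of $W'$. For a subbundle $U\subset W$ on $X$, let $U'$ be the saturation of its pullback in $W'$, and put $k(U)=\dim(U_x\cap F)$. Then $U'/U=(U_x\cap F)\otimes\sO(D)|_D$, so
\begin{equation}\label{eq:det}
\det U'=(\det U)\big(k(U)D\big),\qquad\deg U'=\deg U+k(U)/n.
\end{equation}
The bundle $W'$ is equivariant for the Galois group of $\pi$. Its Harder--Narasimhan filtration is therefore of the form $0=U_0'\subset\dots\subset U_s'=W'$, for subbundles $U_i\subset W$. Since $\deg W'\ge0$, all the $U_i'$ have non-negative degree. Since $W$ is semistable and $n>N$, \eqref{eq:det} forces $\deg U_i=0$. Let $r_i$ be the rank of $U_i'/U_{i-1}'$. The slope of this quotient is $a_i/n$, where
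$$a_i=\big(k(U_i)-k(U_{i-1})\big)/r_i,\qquad 1\ge a_1>\dots>a_s\ge0.$$
After blowing up $\sZ$, we may assume that the $U_i'$ extend to subbundles $\sU_i'\subset\sW'$. Let $\sQ_i=\sU'_i/\sU'_{i-1}$.

Next we claim that
\begin{equation}\label{eq:claim}
\hc_1(\sU_i')\cdot\hat x\le m+2Nc/n.
\end{equation}
We drop the index $i$, and write $k=k(U)$. Let $\sU$ be the saturation of $U$ in $\sW$ on the regular surface $\sX$. It is locally free, and its metrics are flat. Thus $\hc_1(\sU)\cdot\hat x$ is the degree of $\sU|_{\bar x}$. This lattice is contained in the saturated lattice of $U_x$, so $\hc_1(\sU)\cdot\hat x\le m$.

By \eqref{eq:det}, the hermitian line bundles $\det\sU'$ and $(\det\sU)(kD)$ differ by a vertical divisor $\Delta$ and a smooth function $\psi$, the logarithm of the ratio of the metrics. Consider a vertical curve of $\sZ$ which is not contracted by $\pi$. Its generic point does not lie on $D$, and maps to a point of codimension $1$ of $\sX$, where $\sU$ is a subbundle of $\sW$. At that generic point $\sU'=\sU$. Hence $\Delta$ is contracted by $\pi$, and $\Delta\cdot\hat x=0$ by the projection formula.

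Away from $D$, the norms of $W'$ and $W$ satisfy $e^{-g/n}\|\cdot\|\le\|\cdot\|'\le\|\cdot\|$. It follows that $|\psi|\le Ng/n$, and so $\psi$ contributes at most $N/2n$ to the intersection with $\hat x$. Altogether,
$$\hc_1(\sU')\cdot\hat x\le m+\frac kn\,\hat x^2+\frac N{2n},$$
which gives \eqref{eq:claim}.

The class $\hc_1(\sQ_i)-(r_ia_i/n)\hat x$ has degree $0$ on $Z$, so its square is non-positive by (H1). Together with (H3) and (H2), applied on $\sZ$, this gives
$$-h(\sW')\le\sum_i\frac{\hc_1(\sQ_i)^2}{r_i}\le\frac2n\sum_ia_i\,\hc_1(\sQ_i)\cdot\hat x+\frac{Nc}{n^2}.$$
Put $a_{s+1}=0$. Summation by parts, \eqref{eq:claim} and $m\ge0$ yield
$$\sum_ia_i\,\hc_1(\sQ_i)\cdot\hat x=\sum_i(a_i-a_{i+1})\,\hc_1(\sU_i')\cdot\hat x\le m+\frac{2Nc}n.$$
On the other hand, Lemma~\ref{lem:modif} gives
$$-h(\sW')\ge-h(\sW)+\frac2n\,\hdeg F-\frac{Nc}{n^2}.$$
Comparing the two bounds for $-h(\sW')$ proves the proposition.
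\end{proof}

\section{Almost laws and the height gap}\label{sec:gap}

\begin{para}\label{para:constants}
By a theorem of Thom (\cite{Tho13}, see also \cite[\S 2]{CHL21}), for every neighbourhood of $1$ in the unitary group $U(r)$ there is a non-trivial word in two letters whose values on $U(r)^2$ all lie in that neighbourhood. So we may fix a non-trivial reduced word $w=s_1\cdots s_\ell$, with $s_i\in\{y_1^{\pm1},y_2^{\pm1}\}$, such that
\begin{equation}\label{eq:law}
|\tr w(u_1,u_2)-r|\le1/2\qquad\text{for all }u_1,u_2\in U(r).
\end{equation}
Fix an integer $k\ge1$ with $2^{1-k}(k\ell+1)^{2r^2}\le e^{-1}$, and put $N=(r^{2\ell}+1)^k$. These numbers depend only on $r$. With $c$ as in Lemma~\ref{lem:point}, we will prove Theorem~\ref{thm:gap} for
$$\epsilon(X,r)=\frac1{100\,N^4k^2\ell^2\,c}.$$

Let $\sE$ be a model of $E$ with $h(\sE)<\epsilon(X,r)$. A bundle is virtually abelian if the sum of its Jordan--H\"older factors is. By (H3) and (H4), we may therefore assume that $E$ is polystable and $\sE$ is flat. We then choose $x$ as in Lemma~\ref{lem:point}.
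\end{para}

\begin{para}\label{para:H}
Consider the $\sO_K$-module of rank $N$
$$H=\big(\End(\sE_x)^{\otimes\ell}\oplus\sO_K\big)^{\otimes k}.$$
The group $\GL(E_x)^2$ acts on $H\otimes\Qb$ as follows. An element $(u_1,u_2)$ acts on the $i$-th factor $\End(E_x)$ by $a\mapsto u_ja$ if $s_i=y_j$, and by $a\mapsto au_j^{-1}$ if $s_i=y_j^{-1}$. It acts trivially on the summand $\sO_K$. Define $v\in H$ and $f\in H^\vee$ by $v=(1^{\otimes\ell},1)^{\otimes k}$ and $f=f_0^{\otimes k}$, where
$$f_0(a_1\otimes\dots\otimes a_\ell,\,b)=\tr(a_1\cdots a_\ell)-rb.$$
Then
\begin{equation}\label{eq:coeff}
f\big((u_1,u_2)v\big)=\big(\tr w(u_1,u_2)-r\big)^k.
\end{equation}

We realize $H$ as a fibre in two ways. For $j=1,2$, let $\sH_j$ be the bundle on $\sX$ defined by the same formula as $H$, with the $i$-th factor $\End(\sE_x)$ replaced by
\begin{itemize}
\item $\Hom(\sE_x,\sE)$ if $s_i=y_j$,
\item $\Hom(\sE,\sE_x)$ if $s_i=y_j^{-1}$,
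\item the constant bundle $\End(\sE_x)$ otherwise.
\end{itemize}
Both bundles are flat, and both restrict to $H$ on $\bar x$. At each $\sigma$, the monodromy of $\sH_j$ is that of $\sE$, acting through the $j$-th factor of $\GL(E_x)^2$. By Lemma~\ref{lem:tensor} we have $\eta(\sH_j)\le k\ell\,\eta(\sE)$, so
\begin{equation}\label{eq:hH}
h(\sH_j)\le Nk^2\ell^2\,h(\sE)<\frac1{100N^3c}.
\end{equation}

Let $G_\sigma$ be the square of the unitary group of $\sE_{x,\sigma}$. Any $G_\sigma$-invariant hermitian norm on $H_\sigma$ extends, by parallel transport, to a flat metric on each $\sH_j$. By (H4), changing to these metrics does not affect $h(\sH_j)$. We use this freedom to make $v$ and $f$ small.
\end{para}

\begin{lemma}\label{lem:metric}
There is a $G_\sigma$-invariant hermitian norm on $H_\sigma$ for which $\|v\|\,\|f\|\le e^{-1}$.
\end{lemma}
\begin{proof}
Write $H_\sigma=H'\oplus H''$, where $H'$ is the span of $G_\sigma v$ and $H''$ is an invariant complement. The map which sends $\phi$ to the function $u\mapsto\phi(uv)$ embeds the dual of $H'$ into the space of polynomials of degree at most $k\ell$ in the $4r^2$ entries of $u_1^{\pm1}$ and $u_2^{\pm1}$. Hence $d=\dim H'\le(k\ell+1)^{4r^2}$.

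Give the dual of $H'$ the $L^2$-norm of these functions, for the Haar measure of mass $1$, and give $H'$ the dual norm. If $\phi_1,\dots,\phi_d$ is an orthonormal basis, then
$$\|v\|^2=\int_{G_\sigma}\|uv\|^2\,du=\sum_i\int_{G_\sigma}|\phi_i(uv)|^2\,du=d.$$
By \eqref{eq:law} and \eqref{eq:coeff}, we have $\|f|_{H'}\|\le2^{-k}$. Make $H''$ orthogonal to $H'$, with an invariant norm so large that $\|f\|\le2^{1-k}$. The lemma follows from the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Equip $H$ with the norms of Lemma~\ref{lem:metric}, rescaled as in Lemma~\ref{lem:lattice}, and the $\sH_j$ with the corresponding flat metrics. Let $F$ be the subspace given by Lemma~\ref{lem:lattice}, so that $v\in F\subset\ker f$.

Apply Proposition~\ref{prop:key} to $\sW=\sH_j$, with $n=\lceil24N^2c\rceil\le25N^2c$. We have $3Nc/n\le1/8N$, and \eqref{eq:hH} gives $\frac n2h(\sH_j)<1/8N$. Hence there is a subbundle $U$ of degree $0$ in the generic fibre of $\sH_j$ with
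$$\hdeg U_x>\hdeg F-\frac1{4N}.$$
By Lemma~\ref{lem:lattice} this forces $U_x=F$. So $F$ is stable under the monodromy of both $\sH_1$ and $\sH_2$.

Let $\Gamma\subset U(r)$ be the monodromy group of $E$ at the given embedding $\Qb\subset\C$. We have shown that $F_\C$ is stable under $\Gamma\times\Gamma$. As $v\in F\subset\ker f$, formula \eqref{eq:coeff} gives
$$\tr w(\gamma_1,\gamma_2)=r\qquad\text{for all }\gamma_1,\gamma_2\in\Gamma.$$
A unitary matrix of trace $r$ is the identity, so $w$ is a law in $\Gamma$. In particular $\Gamma$ contains no free group of rank $2$, and it is virtually solvable by the Tits alternative \cite{Tit72}. The identity component of its closure is then compact, connected and solvable, hence a torus. Thus $\Gamma$ has an abelian subgroup of finite index.

On the corresponding finite \'etale cover, which is defined over $\Qb$, the bundle $E_\C$ splits into line bundles of degree $0$. The ranks of Jordan--H\"older factors do not change under extension of algebraically closed fields, so $E$ is virtually abelian.
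\end{proof}

\section{Small points, and connections which satisfy $\fD$}\label{sec:small}

\begin{lemma}\label{lem:jordan}
There is a finite \'etale cover $q:X'\to X$ such that $q^*E$ is a sum of line bundles of degree $0$ for every virtually abelian $E\in\sM_X(\Qb)$.
\end{lemma}
\begin{proof}
By Jordan's theorem \cite{Jor78}, there is a $J$ such that every finite subgroup of $U(r)$ has an abelian subgroup of index at most $J$. Let $G$ be the closure of the monodromy group of $E$. Its identity component $T$ is a torus, and $G=T\Phi$ for a finite subgroup $\Phi$. The finite group $T[3\cdot J!]\,\Phi$ has an abelian subgroup $\Phi'$ of index at most $J$, and $\Phi'$ contains $T[3]$. An automorphism of $T$ of finite order which fixes $T[3]$ is trivial, so $\Phi'$ centralizes $T$. Hence $T\Phi'$ is an abelian subgroup of $G$ of index at most $J$. There are only finitely many connected \'etale covers of $X$ of degree at most $J$, and we take for $X'$ a connected \'etale cover which dominates them all.
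\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bog}]
Suppose that $E\in\sM_X(\Qb)$ has $\hat h(E)<\epsilon(X',r)/\deg q$. By Theorem~\ref{thm:gap} for $X'$, the bundle $q^*E$ is virtually abelian, and hence so is $E$. By Lemma~\ref{lem:jordan} and \ref{para:facts},
\begin{equation}\label{eq:NT}
q^*E=L_1\oplus\dots\oplus L_r,\qquad\deg q\cdot\hat h(E)=\sum_ih(L_i).
\end{equation}
The same holds if $E$ is Nori finite. The sum in \eqref{eq:NT} is a N\'eron--Tate height on $A^r$, attached to a symmetric ample class. It vanishes exactly when all the $L_i$ are torsion, that is, when $E$ is Nori finite. This proves (1), and also the implication from (b) to (a).

The maps $\Sigma$ and $q^*:\sM_X\to\sM_{X'}$ are finite. Indeed they are projective with finite fibres; for $q^*$ this holds because $E$ is a summand of $q_*q^*E$. Assume (a), and let $Y'=\Sigma^{-1}(q^*Y)$. By \eqref{eq:NT}, for each $\eta>0$ the points of $Y'$ of N\'eron--Tate height less than $\eta$ have dense image in $q^*Y$. They are therefore dense in some component of $Y'$ which maps onto $q^*Y$. There are finitely many components, so one of them has this property for all $\eta$. By Zhang's theorem \cite{Zha98}, it is a translate of an abelian subvariety by a torsion point. This is (c).

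Finally assume (c). Torsion points are dense in $t+A_0$, so sums of torsion line bundles are dense in $q^*Y$. Their preimages are dense in $Y$, and they are Nori finite. This is (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By \cite[Prop.~3.4]{EK18}, the bundle $E$ is semistable of degree $0$. If $M$ is isotrivial, then $E$ is Nori finite, and $\hat h(E)=0$.

Conversely, suppose the inequality holds. By Theorem~\ref{thm:gap} for $X'$, we may pass to a finite \'etale cover on which the Jordan--H\"older factors of $E$ are line bundles. The pullback of $M$ and its subquotients still satisfy $\fD$ (\cite[\S 3.3]{EK18}). The underlying bundle of an irreducible subquotient is stable of degree $0$, again by \cite[Prop.~3.4]{EK18}, and so has rank $1$. Thus $M$ has virtually solvable monodromy, and its $p$-curvatures vanish for almost all $p$. Grothendieck's conjecture is known in this case (\cite[Thm.~2.9]{Bos01}, \cite[Cor.~4.3.2]{And04}), so $M$ is isotrivial.
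\end{proof}

\begin{para}
We close with some comments on the scope of Theorem~\ref{thm:gap}.

The theorem has no analogue over complex function fields. A unitary local system on a projective surface fibred over a curve has ${\rm ch}_2=0$, however large its monodromy on the fibres may be. In the proof, the arithmetic enters through the strict inequality of Lemma~\ref{lem:metric}, which comes entirely from the archimedean places.

The restriction to curves is not essential. Let $V$ be a smooth projective variety over $\Qb$, and $C\subset V$ a smooth complete intersection of very ample divisors. Since $\pi_1(C(\C))\to\pi_1(V(\C))$ is surjective, a bundle $E$ of rank $r$ on $V$ with a unitary flat structure has virtually abelian monodromy whenever $h(E|_C)<\epsilon(C,r)$.

Breuillard's constant depends only on the rank, whereas ours also involves $c(X)$. We do not know whether this can be avoided. For the same reason, our argument gives no lower bound for the infimum of $h(\pi^*E)/\deg\pi$ over all finite covers $\pi$ of $X$.
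\end{para}

\end{document}
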